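\documentclass[12pt,a4paper]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\T}{\mathbb T}\newcommand{\R}{\mathbb R}\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}\newcommand{\PP}{\mathbb P}
\newcommand{\cM}{\mathcal M}\newcommand{\cG}{\mathcal G}
\newcommand{\cF}{\mathcal F}\newcommand{\cP}{\mathcal P}
\newcommand{\cC}{\mathcal C}\newcommand{\cA}{\mathcal A}
\newcommand{\one}{\mathbf 1}\newcommand{\id}{\mathrm{id}}
\newcommand{\eps}{\varepsilon}\newcommand{\vs}{\varsigma}
\DeclareMathOperator{\diag}{diag}\DeclareMathOperator{\dist}{dist}

\title[Linear response without hyperbolicity]
{Linear response without hyperbolicity for quasi-periodically forced chaos in high dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

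\begin{document}

\begin{abstract}
We prove linear response for a class of smooth deterministic systems, assuming neither uniform nor partial hyperbolicity. Take a family of torus diffeomorphisms which, under independent noise of one given size, mixes and keeps two orbits apart, in the sense of a negative moment of order greater than $2k+4$. Replace the noise by a small, fixed, $C^\infty$ quasi-periodic forcing with one frequency. For most forcings and for all parameters at once, the resulting diffeomorphism has a unique physical measure, this measure is a $C^k$ function of the parameter, and Ruelle's series converges absolutely to its derivative. We verify the hypotheses for $N\ge 4k+9$ strongly kicked standard maps with any weak coupling, conservative or not. These examples have no dominated splitting.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Literature review}

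The long-time averages of a chaotic map $F_\gamma$ are given by its physical measure $\rho_\gamma$, and the linear response is the derivative of this measure in the parameter $\gamma$. For mixing Axiom A attractors, Ruelle \cite{Ru97} proved that
\begin{equation}\label{e:ruelle}
 \frac{d}{d\gamma}\rho_\gamma(\Phi)=\sum_{n\ge0}\rho_\gamma\big(X(\Phi\circ F_\gamma^n)\big),
 \qquad X:=(\partial_\gamma F_\gamma)\circ F_\gamma^{-1}.
\end{equation}
The integrands grow exponentially, and the convergence is explained by an integration by parts along unstable manifolds. Ni and Tong \cite{NT} turned that integration by parts into the equivariant divergence formula, which is evaluated on one orbit and is designed for high dimensions. But the high-dimensional systems of interest are seldom uniformly hyperbolic. For them, one does not know whether the derivative exists, or whether the series converges.

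Without uniform hyperbolicity, linear response can fail \cite{Ba,Zh}. The positive results use some other structure, such as partial hyperbolicity \cite{Do,DH}, an inducing scheme \cite{BT}, contracting fibers \cite{AB}, or fresh noise at every step \cite{HM}. Still, the chaotic hypothesis of Gallavotti and Cohen \cite{GC} suggests that many degrees of freedom should be enough; see \cite{WG} for supporting models. Ruelle \cite{Ru18} conjectured, on heuristic grounds, that the series in \eqref{e:ruelle} generically converges in spite of tangencies, provided that an SRB measure exists, has nonzero exponents, mixes exponentially, and has large stable dimension.

In such systems even the existence of the measure is a problem. For the standard map, positive Lyapunov exponents were obtained by adding independent noise \cite{BXYo,BXYa} or a strongly hyperbolic drive \cite{BC}. Recent preprints prove positive entropy for the area-preserving map itself \cite{OA,Sl}. Closest to our approach, Dolgopyat, Fayad and Okunev \cite{DFO} repeat a random word of area-preserving maps periodically, and prove mixing estimates up to a time exponential in the length of the word. These works do not address linear response.

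In this paper we prove existence, uniqueness, loss of memory, differentiability and \eqref{e:ruelle} together, for deterministic systems with a small quasi-periodic forcing. We assume no invariant cones and no invariant volume, and we make no assumption on the statistics of the deterministic system. To our knowledge, this is the first proof of linear response, in a freely chosen direction of perturbation, for chaotic smooth diffeomorphisms without a dominated splitting.

Several ingredients are borrowed. Negative moments of tangent vectors control the separation of two orbits, as in Baxendale and Stroock \cite{BS}. Mixing of two orbits gives almost sure mixing of one orbit, as in \cite{DKK,BCG,DD}. Putting a parameter derivative on a transition density is the likelihood ratio method \cite{Gl}. Multiscale random functions of a rotation were used by Chulaevsky \cite{Ch} to imitate independent disorder in Anderson localization. What we add is an induction which carries mixing through all scales, and a weighted estimate which controls parameter derivatives when the dimension is large.

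\subsection{Main results}

Let $\cM=\T^M$, with flat distance $d$. Let $g_\gamma$, $\gamma\in J:=[-1,1]$, be a $C^\infty$ family of diffeomorphisms of $\cM$. Fix a Diophantine number $\alpha$; that is, $1/\dist(t\alpha,\Z)$ is bounded by a polynomial in the integer $t\ge1$.

The forcing is drawn once from a Gaussian measure, and then kept fixed. Take a smooth radial function $\psi\ge0$ on $\R^{1+M}$, supported in the open ball of radius $1/2$, with $\int\psi^2=1$. Write $\cC(|z|)=(\psi*\psi)(z)$. Let $w_m:\T\times\cM\to\R^M$, $m\ge2$, be independent centered Gaussian fields, whose components are independent and have covariance $\cC(2^m\dist)$. For a large integer $m_0$, define
\[
 \omega:=\sum_{m\ge m_0}2^{-m^2}w_m,\qquad
 f_{\gamma,\theta}:=\big(\id+\omega(\theta,\cdot)\big)\circ g_\gamma,\qquad
 F_\gamma(\theta,x):=(\theta+\alpha,f_{\gamma,\theta}x).
\]
Almost surely $\omega$ is $C^\infty$. As $m_0\to\infty$, it tends to zero in probability in the $C^\infty$ topology.

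Our hypotheses concern the \emph{noisy system} $x_{t+1}=(\id+\xi_t)(g_\gamma x_t)$, where the $\xi_t$ are independent copies of $\omega(0,\cdot)$. Let $y_t$ be a second orbit driven by the same $\xi_t$. We assume the following for all $\gamma\in J$ and all $x_0\ne y_0$.
\begin{itemize}
\item[(H0)] The first and second derivatives of $(\gamma,x)\mapsto g_\gamma x$, and the derivative $Dg_\gamma^{-1}$, are bounded by $\Lambda:=2^{m_0^3}$.
\item[(H1)] At $t=m_0^3$, the laws of $x_t$ and $y_t$ have total variation distance at most $1/2$.
\item[(H2)] For $t\ge m_0^3$, we have $\E\, d(x_t,y_t)^{-D}\le \frac12 d(x_0,y_0)^{-D}+2^{m_0D/2}$.
\end{itemize}
Here the total variation distance is $\sup_E|\mu(E)-\mu'(E)|$. Condition (H2) bounds the expected $D$-energy of a cloud of orbits, so $D$ plays the role of a dimension. Only one size of noise is involved.

\begin{theorem}[linear response without hyperbolicity]\label{t:main}
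Fix an integer $k\ge1$ and a real number $D$ with $2k+4<D<M$. Suppose that $m_0$ is large enough in terms of $k,D,M,\alpha,\psi$, and that \textnormal{(H0)--(H2)} hold. Then, for a set of $\omega$ of probability at least $1-2^{-m_0^2}$, the following hold for all $\gamma\in J$.
\begin{itemize}
\item[(a)] $F_\gamma$ is a $C^\infty$ diffeomorphism with an ergodic invariant probability measure $\rho_\gamma=\int\delta_\theta\otimes\rho_{\gamma,\theta}\,d\theta$, whose top Lyapunov exponent is positive. For every $\theta$ and Lebesgue almost every $x$, the orbit of $(\theta,x)$ equidistributes to $\rho_\gamma$. In particular, $\rho_\gamma$ is the only physical measure.
\item[(b)] For every $\Phi\in C^\infty(\T\times\cM)$, the average $\rho_{\gamma,\theta}(\Phi):=\int\Phi(\theta,\cdot)\,d\rho_{\gamma,\theta}$ is a $C^k$ function of $(\theta,\gamma)$. For every smooth probability density $h$ on $\cM$ and every $t\ge3$,
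\[
 \Big\|\int\Phi\circ F_\gamma^t(\theta,x)\,h(x)\,dx-\rho_{\gamma,\theta+t\alpha}(\Phi)\Big\|_{C^k(\T\times J)}\le Ce^{-t/(\log t)^A}.
\]
\item[(c)] Formula \eqref{e:ruelle} holds for every smooth $\Phi$, and its $n$-th term is $O(e^{-n/(\log n)^A})$.
\end{itemize}
Here $A$ is an absolute constant, and $C$ does not depend on $t$.
\end{theorem}

For the examples, take $M=2N$ and the product of $N$ standard maps,
\[
 S(u,v):=(2u-v+K\sin2\pi u,\ u),\qquad u,v\in\T^N,
\]
where the sine acts on each coordinate. We couple them by a map $G_\gamma$, which need not preserve volume.

\begin{theorem}[coupled standard maps]\label{t:std}
Let $k\ge1$ and $N\ge4k+9$. There is $\delta=\delta(N)>0$ with the following property. Let $G_\gamma$ be any $C^\infty$ family of diffeomorphisms of $\T^{2N}$ with $\|G_\gamma-\id\|_{C^1}\le\delta$ for each $\gamma$. For all sufficiently large $K$, the family $g_\gamma=G_\gamma\circ S$ satisfies \textnormal{(H0)--(H2)} with $D=2k+17/4$ and $m_0=\lceil(\log_2K)^{2/5}\rceil$. With probability at least $1-2^{-m_0^2}$, the conclusions of Theorem~\ref{t:main} hold, and no $F_\gamma$ has a dominated splitting on $\T\times\T^{2N}$.
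\end{theorem}

We explain the proof. For a long time, the rotation does not come back close to its starting point. During this time, the small scales of $\omega$ act exactly as independent noise. Hence the mean square of an ensemble average is computed by a Markov chain on pairs of orbits.

Section~\ref{s:one} treats one step of this chain, and shows that each parameter derivative costs one power of the distance between the two orbits. Section~\ref{s:scales} shows that (H1) and (H2) pass from each scale to the next. Section~\ref{s:response} combines the two. If $D$ is large, the negative powers of the distance are affordable, so the parameter derivatives of ensemble averages grow at most like $e^{(\log t)^A}$. The averages themselves converge almost exponentially fast, and interpolation gives Theorem~\ref{t:main}. Section~\ref{s:std} proves Theorem~\ref{t:std}.

\section{Derivative of the two-point operator}\label{s:one}

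\subsection{Notations}

Set $q:=2k+4$. In this section and the next, the constants $C,c>0$ depend only on $k,D,M,\alpha,\psi$, and $m_0$ is large compared with them. Constants $C_g$ may also depend on the family $g_\gamma$ and on $m_0$. For $j\ge0$, define
\[
 m_{j+1}:=m_j^{10},\qquad \ell_j:=2^{-m_j},\qquad \sigma_j:=2^{-m_j^2},\qquad T_j:=2^{\sqrt{m_j}}.
\]
Split $\omega=\omega_j^-+\omega_j^+$ into the terms with $m<m_j$ and those with $m\ge m_j$. Thus $\omega_j^+$ has size about $\sigma_j$, and its values at distance greater than $\ell_j$ are independent. Let $\cF_j$ be the $\sigma$-algebra generated by the $w_m$ with $m_0\le m<m_j$.

The \emph{stage $j$ system} keeps $\omega_j^-$ fixed, and replaces $\omega_j^+$ at step $t$ by an independent copy $\xi_t$:
\[
 x_{t+1}=\phi_{\gamma,\theta+t\alpha}(x_t)+\xi_t(\theta+t\alpha,g_\gamma x_t),\qquad
 \phi_{\gamma,\theta}:=\big(\id+\omega_j^-(\theta,\cdot)\big)\circ g_\gamma.
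\]
We write $\PP_j$ and $\E_j$ for probability and expectation over the $\xi_t$; they are $\cF_j$-measurable. Stage $0$ is the noisy system of the introduction. The random maps need not be invertible. In any of our systems, $f^t$ is the composition of the first $t$ maps, and $Z_t=(x_t,y_t)$ is a pair of orbits of the same maps. Define $V(x,y):=d(x,y)^{-q}$. Then $V\ge c$, and $V$ is integrable because $q<M$.

The next lemma is the reason for the forcing.

\begin{lemma}[small scales act as noise]\label{l:fresh}
Fix $\theta$, and let $i\le j$ and $t\le T_i$. Let $Y$ be a nonnegative or bounded function of the first $t$ maps and of their derivatives in $\theta$ and $\gamma$. Then
\[
 \E_jY=\E[Y\,|\,\cF_j],\qquad\text{and hence}\qquad \E[\E_jY\,|\,\cF_i]=\E_iY.
\]
In $\E[Y|\cF_j]$, the function $Y$ is evaluated on the maps $f_{\gamma,\theta+n\alpha}$, $0\le n<t$.
\end{lemma}

\begin{proof}
By the Diophantine condition, $\dist(n\alpha,\Z)>3\ell_j$ for $1\le n\le T_j$. So the strips $\{|\theta'-\theta-n\alpha|<\ell_j\}\times\cM$, $0\le n<t$, are more than $\ell_j$ apart. The restrictions of the Gaussian field $\omega_j^+$ to these strips are uncorrelated, hence independent. They are also independent of $\cF_j$.
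\end{proof}

The following facts are proved in Appendix~\ref{a:gauss}. Throughout, $\zeta$ and $\zeta'$ are independent standard Gaussian vectors in $\R^M$.

\begin{lemma}[Gaussian estimates]\label{l:gauss}
Let $\xi$ be a copy of $\omega_j^+$.
\begin{itemize}
\item[(i)] For each $n$ and all large $m$, $\PP(\|w_m\|_{C^n}>2^{(n+1)m})\le e^{-2^m}$.
\item[(ii)] At any point and for any unit vector $e\in\R^M$, the pair $(\xi,D_x\xi\,e)$ has the law of $(\vs\zeta,\vs'\zeta')$. Here $\vs,\vs'\ge\sigma_j$ depend only on $j$.
\item[(iii)] The values of $\xi$ at two points of $\T\times\cM$ at distance $r$ have the law of $(\vs_+\zeta-\vs_-\zeta',\ \vs_+\zeta+\vs_-\zeta')$, where
\[
 \sigma_j^2/2\le\vs_+^2\le2\sigma_j^2,\qquad c\,\sigma_j^2r^2\le\vs_-^2\le r^2/(16M).
\]
For $1\le n\le q$, the $n$-th derivatives of $\vs_\pm^2$ in the two points are bounded by $Cr^{2-n}$.
\item[(iv)] For $0\le\nu\le D$, $s\ge0$ and $x\ne y$,
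\[
 \E\big[(1+|\zeta|)^{2q}\,d(x,y+s\zeta)^{-\nu}\big]\le C\,d(x,y)^{-\nu}.
\]
\end{itemize}
\end{lemma}

We call stage $j$ \emph{tame} if $\|w_m\|_{C^q}\le2^{(q+1)m}$ for $m_0\le m<m_j$. In this case $\|\omega_j^-\|_{C^q}\le1/4$, so $\id+\omega_j^-(\theta,\cdot)$ multiplies distances by factors between $3/4$ and $5/4$. Then (H0) and parts (iii) and (iv) give
\begin{equation}\label{e:onestep}
 \E_j\,d(x_1,y_1)^{-\nu}\le C\Lambda^\nu d(x_0,y_0)^{-\nu},\qquad 0\le\nu\le D.
\end{equation}
Part (i) also gives
\begin{equation}\label{e:tail}
 \PP(\|\omega_j^+\|_{C^2}>1/4)\le2e^{-2^{m_j}}.
\end{equation}

\subsection{One derivative costs one power of the distance}

Let the two orbits have their own parameters, $(\theta,\gamma)$ and $(\tilde\theta,\tilde\gamma)$. One step at stage $j$ acts on bounded functions on $\cM\times\cM$ by the two-point operator
\[
 QU(x,y):=\E_j\,U\big(\phi_{\gamma,\theta}x+\xi(\theta,g_\gamma x),\ \phi_{\tilde\gamma,\tilde\theta}\,y+\xi(\tilde\theta,g_{\tilde\gamma}y)\big).
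\]
Define the weighted norms $\|U\|_\nu:=\sup_{x\ne y}d(x,y)^\nu|U(x,y)|$.

\begin{lemma}[derivative of the two-point operator]\label{l:der}
Suppose stage $j$ is tame. Let $\partial^n$ be a derivative of order $n\le q$ in $(\theta,\gamma,\tilde\theta,\tilde\gamma)$, evaluated where $(\tilde\theta,\tilde\gamma)=(\theta,\gamma)$. Then, for $0\le\nu\le q$,
\[
 \|(\partial^nQ)U\|_{\nu+n}\le C_g\,\sigma_j^{-2n}\|U\|_\nu.
\]
\end{lemma}

\begin{proof}
Fix $x\ne y$, and set $r:=d(g_\gamma x,g_\gamma y)\ge d(x,y)/\Lambda$ and $\kappa:=\sigma_j^2r$. Lift the two arguments of $U$ to $\R^M$. By Lemma~\ref{l:gauss}(iii), their half-sum and half-difference are independent Gaussian vectors, with standard deviations $\vs_+$ and $\vs_-$. So $QU(x,y)$ is the integral of $U$ against a product of two Gaussian densities, and only these densities depend on the parameters.

For $1\le l\le q$, the $l$-th derivatives of the means are bounded by $C_g$. Also $1/\vs_\pm\le C/\kappa$ and $|\partial^l\log\vs_\pm|\le C_g\kappa^{-l}$. Consider either standardized variable $\zeta=(\,\cdot-\text{mean})/\vs_\pm$, with the integration variable held fixed. The preceding bounds give $|\partial^l\zeta|\le C_g\kappa^{-l}(1+|\zeta|)$. The logarithm of each density is $-M\log\vs_\pm-|\zeta|^2/2$, up to a constant. Hence the $n$-th derivative of the product is bounded by the product itself times $C_g\kappa^{-n}(1+|\zeta|+|\zeta'|)^{2n}$. Therefore
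\[
 |(\partial^nQ)U(x,y)|\le C_g\kappa^{-n}\|U\|_\nu\,
 \E\big[(1+|\zeta'|)^{2n}\,d(\phi x,\phi y+2\vs_-\zeta')^{-\nu}\big].
\]
Since $d(\phi x,\phi y)\ge3r/4$, the last expectation is at most $Cr^{-\nu}$ by Lemma~\ref{l:gauss}(iv).
\end{proof}

No derivative of $U$ appears in this estimate. It will replace the integration by parts along unstable manifolds.

\section{From independent noise to a fixed forcing}\label{s:scales}

\subsection{The induction}

Define
\[
 L_j:=m_j^3,\qquad B_j:=m_j^5,\qquad\Gamma_j:=2^{m_j^7}.
\]
Starting from $D_0:=D$ and $\lambda_0:=1/L_0$, let
\[
 D_{j+1}:=(1-1/m_j)D_j,\qquad\lambda_{j+1}:=(1-2/m_j)\lambda_j.
\]
Since $m_0$ is large, $D_j\ge q$ and $\lambda_j\ge\lambda_0/2$ for all $j$. We shall propagate an expansion property and a mixing property.
\begin{itemize}
\item[(E$_j$)] For all $\theta,\gamma,x$ and all unit vectors $e$, $\ \E_j|Df^{L_j}(x)e|^{-D_j}\le2^{-\lambda_jL_j}$.
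\item[(M$_j$)] For all $\theta,\gamma$ and any two starting points, the laws at time $L_j$ of the stage $j$ system have total variation distance at most $1/2$.
\end{itemize}
Let $\cG_j\in\cF_j$ be the event that every stage $i\le j$ is tame and satisfies (E$_i$) and (M$_i$). Let $\cG:=\bigcap_j\cG_j$.

\begin{proposition}[all scales are good]\label{p:good}
$\PP(\cG)\ge1-\sigma_0$.
\end{proposition}

The event $\cG_0$ is certain. Indeed, (M$_0$) is (H1). To get (E$_0$), put $y_0=x_0+\eps e$ in (H2), multiply by $\eps^D$, and apply Fatou's lemma as $\eps\to0$. The rest of this section proves the inductive step.

\subsection{Growth of tangent vectors}

\begin{lemma}\label{l:E}
The probability that $\cG_j$ holds, stage $j+1$ is tame, and \textnormal{(E$_{j+1}$)} fails is at most $\sigma_{j+1}$.
\end{lemma}

\begin{proof}
Write $\sigma=\sigma_{j+1}$, $L=L_{j+1}$, $\pi=(\theta,\gamma,x,e)$, and $Y_\pi:=|Df^L(x)e|^{-D_j}$. The number $L$ is a multiple of $L_j$, and $L\le T_j$. So on $\cG_j$, Lemma~\ref{l:fresh}, the Markov property and (E$_j$) give
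\[
 \E[\E_{j+1}Y_\pi\,|\,\cF_j]=\E_jY_\pi\le2^{-\lambda_jL}.
\]
The space of $\pi$ has dimension $2M+1$, so it has a $\sigma^2$-net with at most $C\sigma^{-4M-2}$ points. By Markov's inequality, outside a part of $\cG_j$ of probability $C\sigma^2\le\sigma$,
\begin{equation}\label{e:net}
 \E_{j+1}Y_\pi\le\sigma^{-4M-4}\,2^{-\lambda_jL}\qquad\text{for every $\pi$ in the net.}
\end{equation}

To leave the net, we compare laws of paths. Lift the stage $j+1$ orbit to $\R^M$, and let $e_t$ be the unit vector along $Df^t(x)e$. By Lemma~\ref{l:gauss}(ii), with independent standard Gaussian vectors $\zeta_t,\zeta_t'$,
\begin{align*}
 x_{t+1}&=\phi_{\gamma,\theta+t\alpha}(x_t)+\vs\zeta_t,\\
 v_{t+1}&=\big(I+D_x\omega_{j+1}^-(\theta+t\alpha,g_\gamma x_t)\big)\frac{Dg_\gamma(x_t)e_t}{|Dg_\gamma(x_t)e_t|}+\vs'\zeta'_t,
 \qquad e_{t+1}=\frac{v_{t+1}}{|v_{t+1}|}.
\end{align*}
Moreover, $|Df^L(x)e|=\prod_{t<L}|Dg_\gamma(x_t)e_t|\,|v_{t+1}|$.

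Let $\pi'$ be within $\sigma^2$ of a net point $\pi$. Replace $\pi$ by $\pi'$ while keeping the path $(x_t,v_t)_{1\le t\le L}$ fixed. By (H0) and tameness, each conditional mean moves by at most $C\Lambda^2\sigma^2$, and each factor $|Dg_\gamma(x_t)e_t|$ is multiplied by $1+O(\Lambda^2\sigma^2)$. Thus $Y_{\pi'}\le2Y_\pi$ as functions of the path. Let $R$ be the density of the path law for $\pi'$ with respect to that for $\pi$. Since $\vs,\vs'\ge\sigma$, integrating one Gaussian step at a time gives
\[
 \E_{j+1}R^{m_j}\le\exp(Cm_j^2L\Lambda^4\sigma^2)\le2.
\]
By H\"older's inequality and \eqref{e:net},
\[
 \E_{j+1}Y_{\pi'}^{1-1/m_j}\le4\,(\E_{j+1}Y_\pi)^{1-1/m_j}
 \le4\sigma^{-4M-4}\,2^{-(1-1/m_j)\lambda_jL}\le2^{-\lambda_{j+1}L}.
\]
The last step uses $\lambda_jL/m_j\ge m_j^6m_{j+1}^2/2$. This is (E$_{j+1}$).
\end{proof}

\subsection{Separation of two orbits}

\begin{lemma}\label{l:rep}
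On $\cG_j$, for all $\theta,\gamma$ and all $t\ge0$,
\begin{equation}\label{e:rep}
 \E_jV(Z_t)\le\Gamma_j\big(2^{-t/m_j^4}V(Z_0)+1\big).
\end{equation}
Moreover, let $i=\max(j-1,0)$. On $\cG_i$, for all $t\ge B_j$,
\begin{equation}\label{e:rep2}
 \E_iV(Z_t)\le\ell_j^q\,V(Z_0)+2\ell_j^{-q/2}.
\end{equation}
\end{lemma}

\begin{proof}
First let $j=0$. For $t\ge L_0$, iterate (H2) and apply Jensen's inequality, to get
\[
 \E_0V(Z_t)\le2^{-\lfloor t/L_0\rfloor q/D}V(Z_0)+2\ell_0^{-q/2}.
\]
This gives \eqref{e:rep2}, and also \eqref{e:rep} for $t\ge L_0$. For $t<L_0$, use \eqref{e:onestep}.

Now let $j\ge1$ and $L=L_j$. Let $\cA$ be the event that $\|\xi_t\|_{C^2}\le1/4$ for all $t<L$. On $\cA$, the first two derivatives of $f^L$ and the inverse of $Df^L$ are bounded by $\Lambda^{CL}$. By Taylor's formula, there is a constant $C'$ such that, if $y_0=x_0+\eps e$ with $|e|=1$ and $\eps\le\Lambda^{-C'L}$, then
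\[
 d(x_L,y_L)\ge\tfrac12\eps\,|Df^L(x_0)e|\qquad\text{on }\cA.
\]
For such pairs, (E$_j$) and Jensen's inequality give
\[
 \E_j[V(Z_L)\one_\cA]\le2^q\,2^{-\lambda_jLq/D_j}V(Z_0)\le V(Z_0)/4.
\]
By H\"older's inequality, \eqref{e:onestep} with $\nu=D$, and \eqref{e:tail},
\[
 \E_j[V(Z_L)\one_{\cA^c}]\le\Lambda^{CL}\big(2Le^{-2^{m_j}}\big)^{1-q/D}V(Z_0)\le V(Z_0)/4.
\]
For pairs at distance greater than $\Lambda^{-C'L}$, \eqref{e:onestep} gives $\E_jV(Z_L)\le\Lambda^{CL}$. Hence every pair satisfies $\E_jV(Z_L)\le V(Z_0)/2+\Lambda^{CL}$. Iterate this, and use \eqref{e:onestep} for the last incomplete block. Since $\Lambda^{CL}\le2^{Cm_j^6}$, we obtain \eqref{e:rep}.

Finally, for $j\ge1$, \eqref{e:rep2} follows from \eqref{e:rep} at stage $j-1$, because $\Gamma_{j-1}\le\ell_j^{-1}$ and $B_j/m_{j-1}^4\ge(q+1)m_j$.
\end{proof}

\subsection{Loss of memory}

To obtain Ruelle's series later, we allow the parameter to switch once. Let $p=(\theta,\gamma,\gamma')\in\cP:=\T\times J\times J$, and take integers $0\le\tau,s\le t$. Consider the orbit
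\[
 x_{n+1}=f_{\gamma_n,\theta+n\alpha}(x_n),\qquad\text{where $\gamma_n=\gamma$ for $n<\tau$, and $\gamma_n=\gamma'$ for $n\ge\tau$.}
\]
For $a,b\in\Z^M$, write $\chi_a(x):=e^{2\pi ia\cdot x}$ and define the ensemble average
\begin{equation}\label{e:I}
 I(p)=I^{a,b}_{\tau,s,t}(p):=\int_\cM\chi_a(x_s)\,\chi_b(x_t)\,dx_0.
\end{equation}

\begin{proposition}[loss of memory in mean square]\label{p:mem}
Let $i=\max(j-1,0)$. If $s=0$, $a\ne0$ and $t\le T_i$, then
\[
 \E\big[\one_{\cG_j}|I(p)|^2\big]\le C\,\Gamma_i\,2^{-t/(4B_j)}.
\]
\end{proposition}

\begin{proof}
Write $B=B_j$ and $\ell=\ell_j$. The parameter is constant on a time interval of length at least $t/2$, which starts at some $t_0\in\{0,\tau\}$. From $t_0$ on, mark $n:=\lfloor t/(4B)\rfloor$ consecutive blocks of $2B$ steps each. Call a block \emph{close} if $d(g_{\gamma_l}x_l,g_{\gamma_l}y_l)\le\ell$ at some step $l$ of its second half. Let $\mathcal K$ be the event that at least $n/3$ blocks are close.

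\emph{Step 1: close blocks are rare.} We work at stage $i$, on $\cG_i$. Suppose that $d(g_{\gamma_l}x_l,g_{\gamma_l}y_l)\le\ell$. By tameness and Lemma~\ref{l:gauss}(iii), the conditional expectation of $d(x_{l+1},y_{l+1})$ is at most $2\ell$. By Jensen's inequality, that of $V(Z_{l+1})$ is at least $(2\ell)^{-q}$.

Put $W:=1+\ell^qV$. For a block starting from the pair $z$, \eqref{e:rep2} therefore gives
\[
 \PP_i(\text{close})\le B(2\ell)^q\big(\ell^qV(z)+2\ell^{-q/2}\big)\le\ell\,W(z),
 \qquad \E_i\big[\ell^qV(Z_{\rm end})\big]\le\ell\,W(z).
\]
It follows that $\E_i[\ell^{-\one_{\rm close}}W(Z_{\rm end})]\le3W(z)$. Iterate over the blocks, apply Markov's inequality, and use \eqref{e:rep} up to time $t_0$. For the chain started from $z$ at time $0$, we get
\begin{equation}\label{e:close}
 \PP_i^z(\mathcal K)\le(3\ell^{1/3})^n\,\E_iW(Z_{t_0})\le C\,2^{-n}\,\Gamma_iV(z).
\end{equation}

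\emph{Step 2: coupling.} Now we work at stage $j$, on $\cG_j$. The \emph{product chain} is the chain on pairs in which the two points use independent noises. If $d(g_{\gamma_l}x,g_{\gamma_l}y)>\ell$, then the two-point chain and the product chain have the same transition from $(x,y)$. By (M$_j$), the laws of two product chains after $B$ steps differ by at most $2\cdot2^{-B/L_j}=2\sigma_j$ in total variation, whatever their starting pairs.

We couple two copies $Z,Z'$ of the two-point chain, started from $z,z'$. If they agree at the end of a block, they move together afterwards. Until then they move independently, except in the second halves of blocks. At the middle of a block, sample two paths of the product chain from the current states, so that their endpoints agree with probability at least $1-2\sigma_j$. If the endpoints differ, say that the block \emph{fails}. Let $Z$ follow its sampled path until it reaches a state which makes the block close. From that state, continue $Z$ by the two-point transitions, using new randomness. Do the same for $Z'$. Each of $Z,Z'$ then has the law of the two-point chain.

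If $Z_t\ne Z_t'$, then every block is close for $Z$, is close for $Z'$, or fails. The probability of at least $n/3$ failures is at most $2^n(2\sigma_j)^{n/3}\le2^{-n}$. So the function $U(z):=\E_j^z[\chi_b(x_t)\overline{\chi_b(y_t)}]$ satisfies
\begin{equation}\label{e:couple}
 |U(z)-U(z')|\le2\big(\PP_j^z(\mathcal K)+\PP_j^{z'}(\mathcal K)+2^{-n}\big).
\end{equation}

\emph{Step 3: averaging.} By Lemma~\ref{l:fresh}, and since $a\ne0$,
\[
 \E\big[|I|^2\,\big|\,\cF_j\big]=\iint\chi_a(x)\overline{\chi_a(y)}\,U(x,y)\,dx\,dy\le\iint|U(z)-U(z')|\,dz\,dz'.
\]
The same lemma and $\cG_j\subset\cG_i$ give $\E[\one_{\cG_j}\PP_j^z(\mathcal K)]\le\E[\one_{\cG_i}\PP_i^z(\mathcal K)]$. Now combine \eqref{e:couple} with \eqref{e:close}, and use that $V$ is integrable.
\end{proof}

\subsection{Mixing at the next scale}

\begin{lemma}\label{l:M}
The probability that $\cG_j$ holds, stage $j+1$ is tame, and \textnormal{(M$_{j+1}$)} fails is at most $\sigma_{j+1}$.
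\end{lemma}

\begin{proof}
Write $\sigma=\sigma_{j+1}$, $L=L_{j+1}$ and $i=\max(j-1,0)$, and fix $(\theta,\gamma)$. After one step of stage $j+1$ from any point, the law is a periodized Gaussian. Its $a$-th Fourier coefficient is bounded by $e^{-2\sigma^2|a|^2}$. The other $L-1$ steps act on Fourier coefficients by the matrix
\[
 H(a,b):=\E_{j+1}I^{a,b}_{0,0,L-1}(\theta+\alpha,\gamma,\gamma).
\]
The noise in the last step gives $|H(a,b)|\le e^{-2\sigma^2|b|^2}$. For two starting points, the terms with $a=0$ cancel. Summing the Fourier series, the total variation distance at time $L$ is at most
\[
 Y:=2\sum_{a\ne0}\sum_be^{-\sigma^2(|a|^2+|b|^2)}|H(a,b)|^{1/2},
\]
which does not depend on the starting points.

Since $L\le m_i^{300}\le T_i$, Jensen's inequality and Proposition~\ref{p:mem} give
\[
 \E[\one_{\cG_j}Y]\le C\sigma^{-2M}\big(\Gamma_i\,2^{-L/(4B_j)}\big)^{1/4}\le\sigma^6.
\]
Here we used $L/B_j=m_{j+1}^{5/2}$ and $\Gamma_i\le2^{m_{j+1}}$. Take a $\sigma^2$-net in $\T\times J$ with at most $C\sigma^{-4}$ points. Outside a part of $\cG_j$ of probability $C\sigma^2\le\sigma$, we have $Y\le1/4$ on the whole net.

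Moving $(\theta,\gamma)$ by $\sigma^2$ moves the mean of each step by at most $C\Lambda\sigma^2$. So it changes the law at time $L$ by at most $CL\Lambda\sigma\le1/8$ in total variation. This proves (M$_{j+1}$).
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p:good}]
By Lemmas~\ref{l:gauss}(i), \ref{l:E} and \ref{l:M},
\[
 \PP(\cG^c)\le\sum_{m\ge m_0}e^{-2^m}+2\sum_{j\ge1}\sigma_j\le\sigma_0.\qedhere
\]
\end{proof}

\section{Linear response of the deterministic system}\label{s:response}

This section proves Theorem~\ref{t:main}. On $\cG$ we have $\|\omega\|_{C^1}\le1/4$, so every $F_\gamma$ is a diffeomorphism. We use the symbols
\[
 \Theta_t=Ce^{(\log t)^A},\qquad\eps_t=Ce^{-t/(\log t)^A}
\]
for bounds of these forms; for $t<3$ they mean constants. The absolute constant $A$ may increase from line to line. From now on, $C$ may depend on $g$ and $m_0$. In almost sure statements, it may also depend on $\omega$ and on the test functions.

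\subsection{Ensemble averages have no gradient explosion}

\begin{proposition}[derivatives in mean square]\label{p:der}
Let $I$ be as in \eqref{e:I}, with $t\le T_j$. On $\cG_j$, for every multi-index $|\beta|\le k+2$,
\[
 \E_j|\partial_p^\beta I(p)|^2\le C_g\,t^q\,\sigma_j^{-2q}\,\Gamma_j^{q+3},
\]
uniformly in $p,a,b,\tau,s$.
\end{proposition}

\begin{proof}
The $C^n$ norms of the Gaussian fields have all moments, so we may differentiate under the expectation:
\[
 \E_j|\partial_p^\beta I(p)|^2=\partial_p^\beta\partial_{\tilde p}^\beta\,\E_j\big[I(p)\overline{I(\tilde p)}\big]\Big|_{\tilde p=p}.
\]
Let $Q_n$ be the two-point operator of step $n$, where the first orbit uses $p$ and the second uses $\tilde p$. Since the steps are independent,
\[
 \E_j\big[I(p)\overline{I(\tilde p)}\big]
 =\iint Q_0\cdots Q_{s-1}\Big[(\chi_a\otimes\overline{\chi_a})\;Q_s\cdots Q_{t-1}(\chi_b\otimes\overline{\chi_b})\Big]\,dx\,dy.
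\]
We take $2|\beta|\le q$ derivatives, so the Leibniz rule produces at most $t^q$ terms. In each term, cut the product at the differentiated factors and at the times $s$ and $\tau$. This leaves at most $q+3$ strings of undifferentiated factors.

At $\tilde p=p$, each string is a transition operator of the two-point chain with a constant parameter. For $0\le\nu\le q$ and any length $n$, Jensen's inequality and \eqref{e:rep} give
\[
 \E_j\,d(x_n,y_n)^{-\nu}\le\big(C\Gamma_jV(Z_0)\big)^{\nu/q}\le C\Gamma_j\,d(x_0,y_0)^{-\nu}.
\]
So each string has norm at most $C\Gamma_j$ with respect to $\|\cdot\|_\nu$. Multiplication by $\chi_a\otimes\overline{\chi_a}$ preserves these norms.

Read the term from right to left, starting with $\|\chi_b\otimes\overline{\chi_b}\|_0=1$. By Lemma~\ref{l:der}, each differentiated factor raises $\nu$ by the order of its derivative. We end with $\nu\le q$, so the integrand is bounded by $C_g\sigma_j^{-2q}\Gamma_j^{q+3}V(x,y)$, which is integrable.
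\end{proof}

\begin{proposition}[all parameters at once]\label{p:as}
Almost surely on $\cG$, for all $a,b,\tau,s,t$,
\begin{align}
 \|I^{a,b}_{\tau,s,t}\|_{C^k(\cP)}&\le\langle a\rangle^M\langle b\rangle^M\,\Theta_t,\label{e:slow}\\
 \|I^{a,b}_{\tau,0,t}\|_{C^k(\cP)}&\le\langle a\rangle^M\langle b\rangle^M\,\eps_t\qquad\text{if }a\ne0,\label{e:fast}
\end{align}
where $\langle a\rangle:=1+|a|$.
\end{proposition}

\begin{proof}
Let $j(t)$ be the least $j$ with $t\le T_j$. If $j(t)\ge1$, then $t>T_{j(t)-1}$, and so
\begin{equation}\label{e:jt}
 m_{j(t)}\le(\log_2t)^{20}.
\end{equation}
Apply Proposition~\ref{p:der} and Lemma~\ref{l:fresh} with $j=j(t)$, and Proposition~\ref{p:mem} with $j=j(t)+1$. Integrating over $\cP$, we get
\[
 \E\big[\one_\cG\|I\|^2_{H^{k+2}(\cP)}\big]\le\Theta_t,\qquad
 \E\big[\one_\cG\|I\|^2_{L^2(\cP)}\big]\le\eps_t,
\]
where the second bound is for $s=0$ and $a\ne0$. Divide each inequality by its right side, and sum over all indices with the summable weights $\langle a\rangle^{-2M}\langle b\rangle^{-2M}(1+t)^{-4}$. The resulting random series have finite expectation. So, almost surely on $\cG$,
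\[
 \|I\|_{H^{k+2}}\le\langle a\rangle^M\langle b\rangle^M\Theta_t,\qquad
 \|I\|_{L^2}\le\langle a\rangle^M\langle b\rangle^M\eps_t,
\]
with the same restriction on the second bound. Since $\cP$ has dimension three, Sobolev embedding and interpolation give
\[
 \|I\|_{C^k}\le C\|I\|_{H^{k+7/4}}\le C\|I\|_{L^2}^{\eta}\,\|I\|_{H^{k+2}}^{1-\eta},\qquad\eta=\frac1{4k+8}.
\]
Both claims follow.
\end{proof}

\subsection{The measure and Ruelle's formula}

\begin{proof}[Proof of Theorem~\ref{t:main}(b) and (c)]
Fix $\omega\in\cG$ satisfying Proposition~\ref{p:as}, and a smooth $\Phi$. For $0\le n\le t$, define
\[
 U_{t,n}(\theta,\gamma,\gamma'):=\int\Phi\circ F_{\gamma'}^n\circ F_\gamma^{t-n}(\theta-t\alpha,x)\,dx.
\]
The difference $U_{t+1,n}-U_{t,n}$ is the same integral with the extra factor $h_t(x)-1$. Here $h_t$ is the density of the image of Lebesgue measure under $f_{\gamma,\theta-(t+1)\alpha}$. This factor has zero mean in $x$, and it is smooth in $(\theta,\gamma,x)$ with bounds independent of $t$. Expand it and $\Phi$ in Fourier series in $x$. The coefficients decay rapidly in $C^k(\cP)$, so \eqref{e:fast} gives
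\begin{equation}\label{e:cauchy}
 \|U_{t+1,n}-U_{t,n}\|_{C^k(\cP)}\le\eps_t,\qquad\text{uniformly in }n\le t.
\end{equation}

First take $n=0$. By \eqref{e:cauchy}, the images of Lebesgue measure from the fiber over $\theta-t\alpha$ converge weakly, as $t\to\infty$, to a probability measure $\rho_{\gamma,\theta}$. Moreover, $U_{t,0}$ is within $\eps_t$ of $\rho_{\gamma,\theta}(\Phi)$ in $C^k$. Passing to the limit shows that $(f_{\gamma,\theta})_*\rho_{\gamma,\theta}=\rho_{\gamma,\theta+\alpha}$, so $\rho_\gamma$ is invariant. This proves (b) for $h=1$. For general $h$, also expand $h-1$ and use \eqref{e:fast}. We record that the constant in the $C^0$ part of (b) is at most $C\|\Phi\|_{C^{2M+1}}$, with $C$ independent of $\Phi$.

Next fix $n$ and let $t\to\infty$. The limit is
\[
 U_{\infty,n}=\int\Phi\circ F_{\gamma'}^n(\theta-n\alpha,x)\,d\rho_{\gamma,\theta-n\alpha}(x).
\]
By \eqref{e:cauchy}, it is within $\eps_n$ of $U_{n,n}$ in $C^k$. But $U_{n,n}$ is $U_{n,0}$ with $\gamma'$ in place of $\gamma$, so it is within $\eps_n$ of $\rho_{\gamma',\theta}(\Phi)$. Integrating in $\theta$,
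\[
 \big\|\rho_\gamma(\Phi\circ F_{\gamma'}^n)-\rho_{\gamma'}(\Phi)\big\|_{C^k(J\times J)}\le\eps_n.
\]
Differentiate in $\gamma'$ at $\gamma'=\gamma$. By the chain rule, the derivative of $\Phi\circ F_{\gamma'}^n$ is $\sum_{l<n}X(\Phi\circ F_\gamma^l)\circ F_\gamma^{n-l}$. Since $\rho_\gamma$ is invariant,
\[
 \Big|\sum_{l=0}^{n-1}\rho_\gamma\big(X(\Phi\circ F_\gamma^l)\big)-\frac d{d\gamma}\rho_\gamma(\Phi)\Big|\le\eps_n.
\]
This proves \eqref{e:ruelle}. Subtracting two consecutive partial sums gives the bound on its terms.
\end{proof}

\subsection{Sampling the measure by an orbit}

\begin{proof}[Proof of Theorem~\ref{t:main}(a)]
For equidistribution and ergodicity, it suffices to treat the countably many characters $\Phi$ of $\T\times\cM$. Put $\Phi_t:=t^{-1}\sum_{n<t}\Phi\circ F_\gamma^n$. For $t_0=0$ or $t_0=t^2$, let $v_t(\theta,\gamma)$ be the variance of $\Phi_t\circ F_\gamma^{t_0}(\theta,\cdot)$ under Lebesgue measure on $\cM$. We claim that, almost surely on $\cG$,
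\begin{equation}\label{e:var}
 \sup_{\theta,\gamma}v_t\le2t^{-1/2}\qquad\text{for all large }t.
\end{equation}

Take $j=j(t^2+t)$, and run the stage $j$ system from a Lebesgue distributed point. Consider the sum of $\Phi$ over the times $t_0,\dots,t_0+t-1$, and reveal the positions at these times one by one. By (M$_j$), the increments of the resulting Doob martingale are bounded by $CL_j$. By Azuma's inequality, the time average deviates from its mean by more than $t^{-1/4}$ with probability at most $4\exp(-c\sqrt t/L_j^2)$. A variance is at most the mean square distance to any constant, and $|\Phi_t|\le1$. So Lemma~\ref{l:fresh} and \eqref{e:jt} give
\[
 \E\big[\one_\cG\,(v_t-t^{-1/2})_+\big]\le Ce^{-t^{1/3}}.
\]
Hence $\iint(v_t-t^{-1/2})_+\,d\theta\,d\gamma\le Ce^{-t^{1/4}}$ for all $t$, almost surely on $\cG$. On the other hand, expanding the variance and using \eqref{e:slow} shows that $\|v_t\|_{C^1}\le\Theta_t$. If $v_t>2t^{-1/2}$ at some point, then the integral is at least $c\,t^{-3/2}\Theta_t^{-2}$. This is impossible for large $t$, which proves \eqref{e:var}.

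\emph{Equidistribution.} Fix any $(\theta,\gamma)$. The rotation is uniquely ergodic and $\theta\mapsto\rho_{\gamma,\theta}(\Phi)$ is continuous, so
\begin{equation}\label{e:mean}
 \rho_{\gamma,\theta}(\Phi_t)=\frac1t\sum_{n<t}\rho_{\gamma,\theta+n\alpha}(\Phi)\longrightarrow\rho_\gamma(\Phi),\qquad\text{uniformly in }\theta.
\end{equation}
By (b), $\int\Phi_t(\theta,x)\,dx$ has the same limit. By \eqref{e:var} with $t_0=0$, the variances are summable along $t=n^4$. So $\Phi_{n^4}(\theta,x)\to\rho_\gamma(\Phi)$ for almost every $x$. Since $\Phi$ is bounded and $(n+1)^4/n^4\to1$, the whole sequence converges.

\emph{Ergodicity.} The $C^{2M+1}$ norms of $\Phi_t$ and $|\Phi_t|^2$ are at most $e^{Ct}$. So by (b), the variance $v_t$ with $t_0=t^2$ differs from the variance of $\Phi_t$ under $\rho_{\gamma,\theta+t^2\alpha}$ by at most $e^{Ct}\eps_{t^2}$, which tends to zero. With \eqref{e:var} and \eqref{e:mean}, this shows that $\Phi_t\to\rho_\gamma(\Phi)$ in $L^2(\rho_\gamma)$. Hence $\rho_\gamma$ is ergodic.

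\emph{Positive exponent.} Fix a rational $\gamma$ and a unit vector $e$, and let $\lambda:=\lambda_0/(4D)$. By (E$_j$), Jensen's inequality and Lemma~\ref{l:fresh},
\[
 \E\Big[\one_\cG\iint|Df^{L_j}(x)e|^{-q}\,d\theta\,dx\Big]\le2^{-2q\lambda L_j}.
\]
By the Borel--Cantelli lemma, almost surely on $\cG$, almost every $(\theta,x)$ satisfies $|Df^{L_j}(x)e|\ge2^{\lambda L_j}$ for all large $j$. Choose such a point whose orbit equidistributes. Cut its orbit into blocks of length $n$, use submultiplicativity, and average over the $n$ possible offsets. This gives
\[
 \frac1n\,\rho_\gamma\big(\log_2\|Df^n\|\big)\ge\lambda\qquad\text{for every }n\ge1.
\]
The left side is continuous in $\gamma$ by (b), so the inequality holds for all $\gamma\in J$. Finally, let $n\to\infty$.
\end{proof}

\section{Coupled standard maps}\label{s:std}

This section proves Theorem~\ref{t:std}. Constants may depend on $k$, $N$ and the family $G_\gamma$, but not on $K$. The constants which multiply $\delta$ depend only on $N$. Write $\sigma=\sigma_0$. By our choice of $m_0$, we have $\sigma=K^{-o(1)}$, and $\Lambda$ exceeds every fixed power of $K$. So (H0) holds for large $K$. Note also that $2k+4<D<N/2$.

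We use van der Corput's lemma \cite[Chapter VIII]{St}. If $|\varphi^{(n)}|\ge\mu$ on an interval, with $\varphi'$ monotone when $n=1$, then on this interval
\[
 \Big|\int e^{i\varphi}h\Big|\le C_n\,\mu^{-1/n}\Big(\sup|h|+\int|h'|\Big).
\]
For us, $h$ is a periodized Gaussian density of width comparable to $\sigma$, so the last factor is at most $C/\sigma$.

\subsection{Mixing}

Let $(u,v)$ be any fixed point plus one step of noise, and let $U$ be an independent uniform point of $\T^N$. We compare the Fourier coefficients of the laws of $S(u,v)$ and $(U,u)$ at a frequency $(a,b)$. They agree if $a=0$. If some $a_i\ne0$, then the second coefficient vanishes. For the first, integrate in $u_i$. The phase is a linear function plus $2\pi a_iK\sin2\pi u_i$. The circle splits into four arcs, on each of which its second or third derivative has modulus at least $cK$. Thus all Fourier coefficients differ by at most $C\sigma^{-1}K^{-1/3}$.

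Now apply $G_\gamma$ and add the next noise. The new density at any point is the integral, against the old law, of a function whose Fourier coefficients have absolute sum at most $\sigma^{-C}$. So the two new laws differ by $o(1)$ in total variation. By mixing over the fixed point, this holds for any $(u,v)$ which has just received the noise.

Write $x_t=(u_t,v_t)$. Up to $o(1)$, the law of $x_2$ is that of $G_\gamma(U,u_1)$ plus noise. For small $\delta$, the first component of $G_\gamma(\cdot,u_1)$ is a diffeomorphism of $\T^N$ with Jacobian at most $4/3$. So, up to $o(1)$, the law of $u_2$ has density at least $3/4$. Likewise, up to $o(1)$, the law of $x_3$ is that of $G_\gamma(U',u_2)$ plus noise, where $U'$ is a new uniform point. Hence it is within $o(1)$ of a law which dominates $3/4$ times a probability measure independent of $x_0$. The laws from any two starting points thus differ by at most $1/4+o(1)$ at all times $t\ge3$. This proves (H1).

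\subsection{Separation}

Let $r_t:=d(g_\gamma x_t,g_\gamma y_t)$, and condition on the pair at time $t$. By Lemma~\ref{l:gauss}(iii), the $u_i$-coordinates of $x_{t+1}$ and $y_{t+1}$ are $\bar u_i\mp z_i/2$, where $\bar u_i$ and $z_i$ are independent Gaussian variables. The standard deviation of $\bar u_i$ is comparable to $\sigma$, and that of $z_i$ is at least $c\sigma r_t$. Let $z_i'$ be the difference of the $v_i$-coordinates. After applying $S$, the difference of the $u_i$-coordinates is
\[
 \Delta_i=2z_i-z_i'+2K\sin(\pi z_i)\cos(2\pi\bar u_i)\pmod1.
\]
The variables $\Delta_1,\dots,\Delta_N$ are independent.

Condition also on $z_i$ and $z_i'$. Van der Corput's lemma with $n=1,2$ gives
\[
 |\E e^{2\pi il\Delta_i}|\le C\sigma^{-1}|lK\sin\pi z_i|^{-1/2},\qquad l\ne0.
\]
For $0<\eta\le1$, majorizing an indicator by a Fej\'er kernel gives
\[
 \PP\big(\dist(\Delta_i,\Z)\le\eta\big)\le C\eta\sum_{|l|\le1/\eta}|\E e^{2\pi il\Delta_i}|
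 \le C\eta+\frac C\sigma\Big(\frac{\eta}{K|\sin\pi z_i|}\Big)^{1/2}.
\]
Average over $z_i$, using $\E|\sin\pi z_i|^{-1/2}\le C(\sigma r_t)^{-1/2}$, and multiply over $i$. Since $G_\gamma$ changes distances by at most a factor of two,
\[
 \PP(r_{t+1}\le\eta\,|\,x_t,y_t)\le C\eta^N+C\Big(\frac\eta{K\sigma^3r_t}\Big)^{N/2}.
\]
Because $D<N/2$, it follows that
\[
 \E[r_{t+1}^{-D}\,|\,x_t,y_t]\le C+C(K\sigma^3r_t)^{-D}\le C+K^{-D/2}r_t^{-D}.
\]
Now $r_0\ge c\,d(x_0,y_0)/K$, and $\E\,d(x_{t+1},y_{t+1})^{-D}\le C\,\E\,r_t^{-D}$ by Lemma~\ref{l:gauss}(iv). So for all $t\ge4$,
\[
 \E\,d(x_t,y_t)^{-D}\le CK^{-D/2}d(x_0,y_0)^{-D}+C.
\]
This proves (H2).

\subsection{There is no dominated splitting}

A dominated splitting is a continuous invariant splitting $E\oplus E'$ into nonzero subbundles such that, for some $n$, we have $|DF^ne|\le\frac12|DF^ne'|$ for all unit vectors $e\in E$ and $e'\in E'$ at the same point. We use two standard facts about compact invariant sets \cite{BDV,CP}. There is at most one dominated splitting with a given $\dim E'$. If a continuous field of $l$-dimensional cones is mapped strictly into itself, then there is one with $\dim E'=l$, and $E'$ lies in the cones.

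Fix $\omega\in\cG$ and $\gamma$. By tameness, $\|\omega\|_{C^1}\to0$ as $K\to\infty$. So $f_{\gamma,\theta}=H_\theta\circ S$, where $H_\theta-\id$ is $O(\delta)$ in $C^1(\T\times\cM)$. We shall find two invariant circles on which any dominating bundle would behave differently with respect to orientation.

Let $\mathbf n_i:=\lfloor K\sqrt{1-16^{-i}}\rfloor$ for $1\le i\le N$. The equation $K\sin2\pi u=\mathbf n_i$ has two solutions $u_i^\pm\in(0,1/2)$, with $\cos2\pi u_i^\pm=\pm4^{-i}+o(1)$. Lift $F_\gamma$ to a map $\tilde F$ of $\R^{1+2N}$, using the lift $(2u-v+K\sin2\pi u-\mathbf n,\ u)$ of $S$ and the lift of $H_\theta$ near the identity. Let $u^*$ be either $(u_1^+,u_2^+,\dots,u_N^+)$ or $(u_1^-,u_2^+,\dots,u_N^+)$.

Write $H_\theta^{-1}=\id+(\eta_\theta,\eta'_\theta)$. The graph of a $1$-periodic curve $x(\theta)=(u(\theta),v(\theta))$ is invariant under $\tilde F$ if
\begin{align*}
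 K\sin2\pi u(\theta)&=\mathbf n-2u(\theta)+v(\theta)+u(\theta+\alpha)+\eta_\theta(x(\theta+\alpha)),\\
 v(\theta+\alpha)&=u(\theta)-\eta'_\theta(x(\theta+\alpha)).
\end{align*}
Solve for the unknowns on the left, using the local inverse of the sine near $u^*$. This defines a self-map of the set of continuous periodic curves with $|u-u^*|\le K^{-1/2}$ and $|v-u^*|\le1$. For small $\delta$ and large $K$, it contracts the norm $\max(2\sup|u|,\sup|v|)$. So each choice of $u^*$ gives an invariant curve of the same lift $\tilde F$.

Along either curve, let $\mathsf A$ be the diagonal matrix with entries $\mathsf A_i=2+2\pi K\cos2\pi u_i(\theta)$. Then
\[
 DS=\begin{pmatrix}\mathsf A&-I\\ I&0\end{pmatrix}
 =\begin{pmatrix}I&0\\ \mathsf A^{-1}&I\end{pmatrix}
 \begin{pmatrix}\mathsf A&0\\0&\mathsf A^{-1}\end{pmatrix}
 \begin{pmatrix}I&-\mathsf A^{-1}\\0&I\end{pmatrix}.
\]
The triangular factors are $I+O(1/K)$. Use the last one as a change of frame, include the $\theta$ direction, and reorder the coordinates. The derivative along the curve becomes
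\[
 \big(I+O(\delta)+O(1/K)\big)\diag(\mathsf A_1,\dots,\mathsf A_N,1,\mathsf A_N^{-1},\dots,\mathsf A_1^{-1}).
\]
The modulus of each diagonal entry is at least three times that of the next. For $1\le l\le2N$, consider the cone of vectors whose first $l$ coordinates have norm at least that of the remaining ones. This cone is mapped strictly into itself.

Suppose that $F_\gamma$ has a dominated splitting with $\dim E'=l$. Along both curves, $E'$ lies in this cone, so we can orient it by projecting to the first $l$ coordinates. The derivative multiplies this orientation by the sign of the product of the first $l$ diagonal entries. On the first curve, all entries are positive. On the second, only the first and the last are negative, so the sign is $-1$.

But the lift of $E'$ to $\R^{1+2N}$ is orientable, and $D\tilde F$ multiplies a global orientation by a constant sign. Each lifted curve is connected and invariant, so the sign computed along it equals this constant. This contradiction completes the proof of Theorem~\ref{t:std}.\qed

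\section{Conclusions}

For the systems studied here, high dimension does the work of hyperbolicity. Each parameter derivative of the two-point motion costs one power of the distance between the orbits, and a large dimension makes these powers integrable. As a result, the physical measure can be sampled by an orbit, it depends differentiably on the parameter, and Ruelle's series gives the derivative, at every parameter.

The result has limits. It does not settle Ruelle's conjecture for unforced maps, since the rotation is what provides the independence in Lemma~\ref{l:fresh}. The exceptional set of forcings depends on the family $g_\gamma$, and we have not optimized the threshold $2k+4$. We do not determine the support of $\rho_\gamma$ or its conditional measures on unstable manifolds; the absence of domination in Theorem~\ref{t:std} refers to the whole phase space.

\appendix
\section{Proof of the Gaussian estimates}\label{a:gauss}

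We prove Lemma~\ref{l:gauss}. The function $\cC$ is smooth and nonnegative, and it vanishes on $[1,\infty)$. It satisfies $\cC(0)=1$, $\cC'(0)=0$, $\cC''(0)<0$, and $\cC(r)<1$ for $r>0$. Hence
\[
 c\min(1,r^2)\le1-\cC(r)\le Cr^2.
\]

(i) Cover $\T\times\cM$ by $2^{(M+1)m}$ cubes of side $2^{-m}$. After rescaling, the restriction of $w_m$ to each cube is a smooth Gaussian field on the unit cube, whose law does not depend on $m$ for large $m$. By Fernique's theorem, its $C^n$ norm exceeds $2^m$ with probability at most $C_ne^{-c_n4^m}$. Now sum over the cubes.

(ii) Each component of $\xi$ has covariance $c_j(r)=\sum_{m\ge m_j}4^{-m^2}\cC(2^mr)$. Since $c_j'(0)=0$, the value and the gradient at a point are independent. Their variances are $\vs^2=c_j(0)\in[\sigma_j^2,2\sigma_j^2]$ and, in each unit direction, $\vs'^2=-c_j''(0)\ge\sigma_j^2$.

(iii) Take $\vs_\pm^2=(c_j(0)\pm c_j(r))/2$. The bounds on $\vs_+$ follow from $0\le c_j(r)\le c_j(0)$. The lower bound on $\vs_-$ comes from the term $m=m_j$, since $r$ is bounded. As a function of the two points, $c_j$ is smooth, its gradient vanishes on the diagonal, and its $C^q$ norm tends to zero as $m_0\to\infty$. This gives the other bounds.

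(iv) Let $r=d(x,y)$. On the ball of radius $r/2$ around $x$, the density of $y+s\zeta$ on the torus is at most $Cr^{-M}$, uniformly in $s$. Indeed, it is at most $Cs^{-M}e^{-r^2/(16s^2)}$ for $s\le1$, and at most $C$ for $s\ge1$. Integrating inside and outside this ball gives $\E\,d(x,y+s\zeta)^{-\nu}\le Cr^{-\nu}$ for $0\le\nu\le(D+M)/2$. For $\nu\le D$, H\"older's inequality then absorbs the factor $(1+|\zeta|)^{2q}$.\qed

\end{document}
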